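# Plancherel measures and Fargues–Scholze parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a $p$-adic field and $\sigma$ an irreducible smooth representation of a Levi subgroup. We prove that the Plancherel measure of $\sigma$ is, up to a positive constant, the ratio of $L$-factors predicted by Langlands, computed from the Fargues–Scholze parameter of $\sigma$. There is no hypothesis on $p$, $G$ or $\sigma$. We deduce the integrality part of Lusztig's conjecture on Hecke algebra parameters for every Bernstein block. We also determine the Fargues–Scholze parameters of $\mathrm{Sp}_{2n}$.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of size $q$. Fix $\ell\ne p$ and identify $k=\overline{\mathbb Q}_\ell$ with $\mathbb C$. Let $P=MN$ and $P^-=MN^-$ be opposite parabolic subgroups of a connected reductive $F$-group $G$, and let $\sigma$ be an irreducible smooth representation of $M(F)$.

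The standard intertwining operators $J_{P|P^-}$ and $J_{P^-|P}$ between $i_{P^-}^G(\sigma\otimes\chi)$ and $i_P^G(\sigma\otimes\chi)$ are rational in the unramified character $\chi$. Their composite is a scalar $j(\sigma\otimes\chi)$. Harish-Chandra's *Plancherel measure* is $\mu=1/j$.

Let $\varphi_\sigma:W_F\to{}^LM$ be the semisimple parameter of Fargues and Scholze [FS], and let $\mathrm{Ad}_M$ be the representation of ${}^LM$ on $\operatorname{Lie}\hat G/\operatorname{Lie}\hat M$.

**Theorem A.** *There is a constant $c>0$ such that, as rational functions of $\chi$,*
$$\mu(\sigma\otimes\chi)=c\cdot\frac{L(1,\mathrm{Ad}_M\circ\varphi_{\sigma\otimes\chi})}{L(0,\mathrm{Ad}_M\circ\varphi_{\sigma\otimes\chi})}.$$

Langlands [L1, Appendix II] conjectured that $\mu$ is given by the $\gamma$-factor of $\mathrm{Ad}_M$ at $s=0$. A $\gamma$-factor depends only on the semisimplified parameter, and here the $\varepsilon$-factor is independent of $\chi$. So Theorem A is Langlands' formula, apart from the value of the constant.

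Suppose $P$ is maximal and $\sigma$ is supercuspidal. By Silberger's formula ([Si]; see [So, §1]), either $\mu$ is a positive constant or, after an unramified twist of $\sigma$,
$$\mu(\sigma\otimes\chi)=c'\prod_{\pm}\frac{(1-X_\alpha^{\pm1})(1+X_\alpha^{\pm1})}{(1-q_\alpha^{-1}X_\alpha^{\pm1})(1+q_{\alpha*}^{-1}X_\alpha^{\pm1})}.\tag{1.1}$$
Here $X_\alpha$ is a character of the torus of unramified characters, $c'>0$, and $q_\alpha\ge q_{\alpha*}\ge1$ are real. The poles of $\mu$ are the non-unitary reducibility points, so Theorem A computes all of these. The numbers $q_\alpha,q_{\alpha*}$ are also the parameters of the affine Hecke algebras attached to Bernstein blocks.

**Corollary B.** *For every Bernstein block of every connected reductive group over a non-archimedean local field, $q_\alpha q_{\alpha*}$ and $q_\alpha/q_{\alpha*}$ are integral powers of $q$. In particular, $q_\alpha$ is an integral power of $q$ whenever $q_{\alpha*}=1$.*

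This is part (i) of Lusztig's conjecture [Lu], as formulated in [So].

For an irreducible bounded representation $\rho$ of $W_F$, let $\tau_\rho$ be the corresponding supercuspidal representation of $\mathrm{GL}_{\dim\rho}(F)$. Put $[a]=|\cdot|^{(a-1)/2}\oplus|\cdot|^{(a-3)/2}\oplus\dots\oplus|\cdot|^{(1-a)/2}$.

**Corollary C.** *(1) Let $\pi$ be an irreducible supercuspidal representation of $\mathrm{Sp}_{2n}(F)$. Let $s_\rho$ be the real $s>0$ at which $\tau_\rho|\det|^s\rtimes\pi$ reduces, and put $s_\rho=0$ if there is none. Then $2s_\rho\in\mathbb Z$ and*
$$\mathrm{Std}\circ\varphi_\pi\cong\bigoplus_\rho\ \bigoplus_{\substack{0<a\le 2s_\rho-1\\ a\equiv 2s_\rho-1\ (2)}}\rho\otimes[a].$$
*(2) Granting Arthur's classification [Ar], $\varphi_\pi$ is the semisimplification of Arthur's parameter for every irreducible representation $\pi$ of $\mathrm{Sp}_{2n}(F)$.*

### Previous results

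*Langlands' formula.* Shahidi [Sh] proved it for generic representations of quasi-split groups, with his own local factors in place of Artin factors. With Artin factors it is known for groups that have a classical local Langlands correspondence, such as $\mathrm{GL}_n$, $\mathrm{GSp}_4$ [GT] and quasi-split classical groups [Ar]. Gan and Lomelí [GL] proved a version over local function fields by a global argument. Helm, Solleveld and Xu [HSX] take the formula as a hypothesis and verify it for a large class of groups. I know of no earlier result covering all $p$-adic groups.

*Lusztig's conjecture.* Aubert and Xu [AX] treated $G_2$. Solleveld [So] treated inner forms of type $A$, pure inner forms of classical groups, and types $G_2$, $F_4$, $E_6$ and ${}^3D_4$. Ohara [Oh], using [AFMO], treated tame groups with $p$ prime to the order of the Weyl group. This left $E_7$, $E_8$ and the quaternionic classical groups at small primes.

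*Compatibility.* Daniels, van Hoften, Kim and Zhang [DvHKZ] proved the analogue of Corollary C(2) in types $A$, $B$, $D$ and for $\mathrm{GSp}_4$, extending work of Hamann, Bertoloni Meli–Hamann–Nguyen and Peng. Their method does not reach type $C_n$ for $n\ge3$. Cotner and Feng [CF] study the parameters of Yu's supercuspidals.

We do not determine the constant $c$. Nor do we prove part (ii) of Lusztig's conjecture, which says that the whole label function occurs for some unipotent block.

### Method

We regard $J_{P|P^-}$ as a rational map between two geometric Eisenstein series on $\mathrm{Bun}_G$. Hecke operators translate it to a sequence $J_n$, $n\in\mathbb Z$, whose divisors satisfy a linear recurrence. For $n\to+\infty$ the divisor is computed by a Zastava space, and hence by Galois cohomology. For $n\to-\infty$ the same is true, with the extra term $\operatorname{ord}j$. The character formula of [HKW] lets us compare the two ends.

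The translation idea is modelled on Vogan and Wallach's use of finite-dimensional representations for real groups [VW]. The Hecke filtration and the factorization of Zastava spaces come from [BG] and [BFGM]. Zastava spaces on the Fargues–Fontaine curve appear in [HHS].

## 2. Set-up

### 2.1. Reduction to rank one

Embed $\sigma$ in $i_Q^M\tau$, with $\tau$ supercuspidal on a Levi subgroup $L$. Up to a positive constant, $j(\sigma\otimes\chi)$ is the product of the rank one factors $j^{L_\alpha}(\tau\otimes\chi)$ over the reduced roots $\alpha$ of $A_L$ in $N$ [Wa, IV.3]. The representation $\mathrm{Ad}_M$ decomposes in the same way on ${}^LL$. Also, $j$ does not change on restriction to $G_{\rm der}$.

Fargues–Scholze parameters are compatible with parabolic induction, twisting and restriction to $G_{\rm der}$ [FS, I.9.6]. So until §8 we assume that **$G$ is semisimple, $P$ is maximal and $\sigma$ is supercuspidal.**

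Let $\xi=\det(\mathrm{Ad}|\mathfrak n)$, a character of $M$, and put $\chi_z=z^{\operatorname{val}\xi}$. The *degree* of an $M$-bundle $E$ on the Fargues–Fontaine curve is $\deg\xi(E)$. Dually, $\xi$ is a central cocharacter of ${}^LM$, so it grades every representation $W=\bigoplus W_i$. We choose the sign so that the Hecke operator $T_{W_i}$ raises degrees by $i$. Then $\mathrm{Ad}_M=r\oplus r^\vee$, with $r$ in positive degrees.

Let $S$ be the centralizer of $\varphi_\sigma$ in $\hat M$. It is reductive, and its representation ring $K_0(S)$ is graded by $\xi$. Let $W_F$ act on $r$ through $\varphi_\sigma$, and put
$$X=[r(1)^{W_F}]+[r(-1)^{W_F}]-2[r^{W_F}]\in K_0(S).$$
We will prove
$$\operatorname{ord}_{z=1}j(\sigma\otimes\chi_z)=\dim X.\tag{2.1}$$

This implies Theorem A. Indeed, $\dim X$ is the order of the pole at $z=1$ of the ratio of $L$-factors. Applying (2.1) to all unramified twists of $\sigma$ shows that the two sides of Theorem A differ by a monomial in $z$. Both have a positive limit as $z\to0$, by (1.1) and by inspection. So the monomial is a positive constant.

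### 2.2. Results used

Put $R=k[z^{\pm1}]$ and $K=k(z)$. We use sheaves with coefficients in $k$, $R$ or $K$, in the six-functor formalism of [Sc], as in [HHS]. On $\mathrm{Bun}_G$ this gives the category $D_{\rm lis}$ of [FS]. We identify representations of $G(F)$ and $M(F)$ with their extensions by zero from the trivial bundle.

**(I)** [FS, Chapters V, VII, IX, X]. The category $D(\mathrm{Bun}_G)$ is glued from the categories $D(G_b(F))$, $b\in B(G)$. A sheaf is compact if and only if it has finitely many nonzero stalks, all compact. It is ULA if and only if $R\mathrm{Hom}$ into it from every compact sheaf is perfect. The Hecke operators $T_V$, for $V\in\mathrm{Rep}(({}^LG)^I)$, carry an action of $W_F^I$ and are compatible with composition and fusion. They preserve compact and ULA sheaves, and $T_V$ is biadjoint to $T_{V^\vee}$. They come from an action of perfect complexes on the stack of $L$-parameters.

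**(II)** [HHS, Theorem 1.2.1 and §2.1]. Consider $\mathrm{Bun}_M\xleftarrow{\mathfrak q}\mathrm{Bun}_P\xrightarrow{\mathfrak p}\mathrm{Bun}_G$. Let $\delta=|\xi|$, viewed as a local system. Then $\mathrm{IC}_P=\delta^{1/2}[-\deg]$ is a square root of the dualizing complex of $\mathrm{Bun}_P$. Put
$$\mathrm{Eis}_P=\mathfrak p_!(\mathfrak q^*(-)\otimes\mathrm{IC}_P),\qquad \mathrm{CT}_P=\mathfrak q_!(\mathfrak p^*(-)\otimes\mathrm{IC}_P).$$
The functor $\mathrm{Eis}_P$ preserves compact sheaves, and ULA sheaves supported on finitely many components. On representations of $M(F)$ it is $i_P^G$. The functor $\mathrm{Eis}_{P^-}$ is left adjoint to $\mathrm{CT}_P$.

**(III)** [HKW, 6.4.5 and 6.5.2]. Let $V$ be irreducible with weights in the root lattice of $\hat G$. Then $\mathsf t=i_1^*T_Vi_{1*}$ preserves finite length complexes of $G(F)$-representations. For strongly regular elliptic $g$,
$$\Theta_{\mathsf t\pi}(g)=\sum_{g'}c(g,g')\,\Theta_\pi(g').$$
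Here $g'$ runs over the conjugacy classes in the stable class of $g$. The $c(g,g')$ are sums of weight multiplicities of $V$, so they are integers, independent of $\pi$, of absolute value at most $\dim V$.

A sheaf over $k$ is called *finite* if it is compact and ULA.

### 2.3. Twists

We view $\chi_z$ as a local system on $\mathrm{Bun}_M$, pulled back from a character sheaf on $\mathrm{Pic}$. The pullback of that character sheaf along $\mathrm{Div}^1\to\mathrm{Pic}$ is an unramified character of $W_F$. So for $W$ of degree $i$ the projection formula gives
$$T_W(A\otimes\chi_z)=T_W(A)\otimes\chi_z\otimes\eta_z^{\,i},\tag{2.2}$$
where $\eta_z$ is unramified and sends Frobenius to $z^{\pm1}$. In the same way, on the stack of modifications of $M$-bundles with $\xi(E')=\xi(E)(\sum\theta_ax_a)$,
$$\delta^{1/2}(E)\otimes\delta^{1/2}(E')^{-1}=\boxtimes_a\,k(\theta_a/2).\tag{2.3}$$

The sign of the Tate twist in (2.3) is independent of $G$, so we check it for $\mathrm{GL}_2$. Consider rank two bundles of degree zero with a line subbundle $\mathcal L$ and a line quotient $\mathcal L'$ of large degree, such that $\mathcal L\to\mathcal L'$ has exactly one zero, which is simple. Here $\theta=2$. This stack is a $\mathbb G_m$-torsor over a component of $\mathrm{Bun}_M\times\mathrm{Div}^1$, so its dualizing complex is $k(2)[4]$. It is also open in $\mathrm{Bun}_P\times_{\mathrm{Bun}_G}\mathrm{Bun}_{P^-}$, in a range where $\mathrm{Bun}_{P^-}\to\mathrm{Bun}_G$ is smooth. So its dualizing complex is also $\delta(E)\otimes\delta(E')^{-1}[4]$, which confirms the sign.

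## 3. Translating the intertwining operator

### 3.1. The Hecke filtration

A *family* is a sheaf $A=A_0\otimes\chi_z\in D(\mathrm{Bun}_M,R)$ with $A_0$ finite. It is compact and ULA over $R$. It is also compact over $k$, because $\operatorname{val}\xi$ is nontrivial on the centre of every $M_b(F)$. By (2.2), Hecke operators preserve families. We write $A_K=A\otimes_RK$.

**Proposition 3.1.** *Let $Q\in\{P,P^-\}$ and $V\in\mathrm{Rep}({}^LG)$.*

*(a) For any sheaf $A$, the sheaf $T_V\mathrm{Eis}_QA$ has a finite $W_F$-equivariant filtration, natural in $V$ and $A$, with graded pieces $\mathrm{Eis}_QT_{V_i}A$. The piece of lowest degree is a subobject if $Q=P$ and a quotient if $Q=P^-$.*

*(b) If $A$ is a family, Frobenius splits this filtration over $K$. The resulting natural isomorphisms*
$$h^Q_V:T_V\mathrm{Eis}_QA_K\xrightarrow{\sim}\mathrm{Eis}_QT_VA_K$$
*satisfy $h^Q_{V'\otimes V}=h^Q_{V'}\circ T_{V'}(h^Q_V)$.*

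*Proof.* By symmetry take $Q=P$.

(a) We allow any finite set of legs. By base change, $T_V\mathrm{Eis}_PA$ is a $!$-pushforward from the stack of bounded modifications $\mathcal E\dashrightarrow\mathcal E'$ of $G$-bundles with a $P$-reduction of $\mathcal E'$. At each geometric point the reduction extends uniquely to $\mathcal E$. Let $i$ be the resulting increase in degree. By [FS, VI.3.1], the locus $\{i\le a\}$ is open, and the stratum $\{i=a\}$ is the stack of degree $a$ modifications of $P$-bundles. Excision gives the filtration.

On a stratum, first push forward along the map that remembers the $P$-reduction of $\mathcal E$ and the modification of $M$-bundles. This map is a base change of $\mathrm{Gr}_P\to\mathrm{Gr}_M$, so it replaces the Satake sheaf $\mathcal S_V$ by its constant term. By (2.3), the ratio of the two sheaves $\mathrm{IC}_P$ is the shift and Tate twist that normalize this constant term. The normalized constant term is $\mathcal S_{V|{}^LM}$, compatibly with fusion [FS, VI.7.13, VI.9.6, §IX.7.1]. This identifies the graded pieces.

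(b) By (2.2), Frobenius on the $i$-th piece is killed by a polynomial with roots in $z^{\pm i}k^\times$. These sets are disjoint for different $i$. So generalized eigenspaces split the filtration over $K$, naturally in $V$ and $A$.

For the last assertion use two legs and chains $\mathcal E\dashrightarrow\mathcal E_1\dashrightarrow\mathcal E'$. Let $i_1$ and $i$ be the increases in degree from $\mathcal E'$ to $\mathcal E_1$ and to $\mathcal E$. The open sets $\{i_1\le a,\ i\le b\}$ give a $\mathbb Z^2$-filtration of $T_{V'}T_V\mathrm{Eis}_PA$, with pieces $\mathrm{Eis}_PT_{V'_{b-a}}T_{V_a}A$. Over $K$ the two Frobenius elements separate all the pieces. So this filtration splits canonically, and we may split it in either order.

Splitting first by $i_1$ gives $h_{V'}\circ T_{V'}(h_V)$. Splitting first by $i$ gives the two-leg map $h_{V'\boxtimes V}$, followed by an identification of the constant term of $\mathcal S_{V'}*\mathcal S_V$ with $\bigoplus\mathcal S_{V'_{b-a}}*\mathcal S_{V_a}$. Away from the diagonal this identification is the Künneth isomorphism. By [FS, VI.9.3] it is therefore the tensor structure of the constant term functor everywhere. Restricting to the diagonal gives the claim. ∎

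### 3.2. Intertwiners and their indices

For a perfect $R$-complex with torsion cohomology, let $\operatorname{len}$ be the alternating sum of the lengths at $z=1$ of its cohomology groups.

An isomorphism over $K$ between two perfect $R$-complexes induces a rational isomorphism of their determinant lines. We call its order at $z=1$ the *index*. For a map defined over $R$, the index is $\operatorname{len}$ of the cone. The index is additive under composition and in long exact sequences.

An *intertwiner* on a family $A$ is an isomorphism $J:\mathrm{Eis}_{P^-}A_K\to\mathrm{Eis}_PA_K$. For compact $C\in D(\mathrm{Bun}_G,k)$, the complexes $R\mathrm{Hom}(C,\mathrm{Eis}_QA)$ are perfect over $R$ by (II). Let $\operatorname{ind}(C,J)$ be the index of the map that $J$ induces between them. It is additive in $C$.

For $V\in\mathrm{Rep}({}^LG)$ define an intertwiner on $T_VA$ by
$$V*J=h_V^P\circ T_V(J)\circ(h_V^{P^-})^{-1}.$$
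Since $T_V(J)$ commutes with Frobenius, $V*J$ is a direct sum of intertwiners $(V*J)_i$ on the families $T_{V_i}A$. By Proposition 3.1, it is natural in $V$ and satisfies $V'*(V*J)=(V'\otimes V)*J$.

The maps $h_V^Q$ respect filtrations defined over $R$ and induce the identity on graded pieces. So they have index zero, and adjunction gives
$$\operatorname{ind}(C,V*J)=\operatorname{ind}(T_{V^\vee}C,J).\tag{3.1}$$

### 3.3. A recurrence

Fix a cocharacter $\lambda_0$ of the split centre $A_M$ that lies in the coroot lattice of $G$ and has $d=\langle\xi,\lambda_0\rangle>0$. Twisting $M$-bundles by $\lambda_0(\mathcal O(1))$ is the Hecke operator $T_\lambda$ of a character $\lambda$ of ${}^LM$ of degree $d$.

From now on $V$ is the irreducible representation of $\hat G$ with extreme weight $\lambda$, extended to ${}^LG$ so that its top graded piece is $\lambda$. Thus, as representations of ${}^LM$,
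$$\lambda^{-1}V=1\oplus Y,\qquad Y\text{ in negative degrees}.$$

Let $\sigma_R=\sigma\otimes\chi_z$ and $\sigma_n=T_\lambda^n\sigma_R$. Let $J_0=J_{P|P^-}$, an intertwiner on $\sigma_0$.

The operations $J\mapsto(V*J)_d$ and $J\mapsto(V^\vee*J)_{-d}$ are mutually inverse. To see this, apply naturality to $1\to V^\vee\otimes V$ and project to the summand $\lambda^{-1}\otimes\lambda$; the other order is the same. So there are intertwiners $J_n$ on $\sigma_n$, for all $n\in\mathbb Z$, with
$$J_{n+1}=(V*J_n)_d,\qquad J_{n-1}=(V^\vee*J_n)_{-d}.$$

Let $\Pi$ be $\sigma_R$ regarded as a representation over $k$. It is a finite sum of copies of $\operatorname{c-Ind}_{M^1}^{M(F)}\sigma$, where $M^1=\ker(\operatorname{val}\xi)$. So it is finitely generated and projective. Define linear forms on $K_0({}^LM)\otimes\mathbb Q$ by
$$f_n^+(W)=\operatorname{ind}(\mathrm{Eis}_{P^-}T_{W^\vee}T_\lambda^n\Pi,\ J_n),\qquad f_n^-(W)=\operatorname{ind}(\mathrm{Eis}_{P}T_{W^\vee}T_\lambda^n\Pi,\ J_n).$$

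**Proposition 3.2.** *For either sign, the following is independent of $n$:*
$$g^\pm(W)=\sum_a(-1)^af^\pm_{n-a}(W\cdot\wedge^aY).$$

*Proof.* Wedging with the line $\lambda\subset V$ makes the representations $\wedge^aV\otimes\lambda^{n-a}$ into a split exact complex of ${}^LM$-representations. Each differential is the inclusion of the summand $\wedge^aV\otimes\lambda$ in $\wedge^aV\otimes V$, followed by the ${}^LG$-map to $\wedge^{a+1}V$.

By §3.2, the intertwiners $\wedge^aV*J_{n-a}$ commute with these differentials. So the alternating sum of their indices is zero. Using (3.1), and Proposition 3.1(a) for the test object, this reads
$$\sum_a(-1)^af^\pm_{n-a}\big(W\cdot\wedge^a(\lambda^{-1}V)\big)=0.$$
Since $\wedge^a(\lambda^{-1}V)=\wedge^aY+\wedge^{a-1}Y$, the sums defining $g^\pm(W)$ for $n$ and $n-1$ agree. ∎

## 4. Comparing $f^+$ and $f^-$

For $B$ compact and $B'$ ULA over $k$, let $\langle B,B'\rangle$ be the Euler characteristic of $R\mathrm{Hom}(B,B')$.

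**Lemma 4.1.** *There is a monic $\Phi\in\mathbb Z[x]$ with $\langle\Phi(T_{V^\vee})B,B'\rangle=0$ for all finite sheaves $B,B'$ on $\mathrm{Bun}_G$.*

*Proof.* If $b$ is not basic, there is a homomorphism $G_b(F)\to\mathbb Z$ that is nontrivial on the centre. A finite length representation $\pi$ of $G_b(F)$ is then the cone of an endomorphism of the compact object $\pi\otimes k[\mathbb Z]$. So $i_{b!}\pi$ has class zero in the Grothendieck group of compact sheaves. Hence, for $B$ finite and $B'$ ULA,
$$\langle B,B'\rangle=\sum_{b\text{ basic}}\mathrm{EP}(i_b^*B,i_b^*B'),$$
where $\mathrm{EP}$ is the Euler–Poincaré pairing. On finite length representations, $\mathrm{EP}$ depends only on the restrictions of the characters to the regular elliptic set [SS, §III.4], [Be].

There are finitely many components of $\mathrm{Bun}_G$, and $T_V$ preserves each of them. Replacing $G$ by an inner form $G_b$, it suffices to treat the neutral component. By the displayed formula we may replace $B'$ by $i_{1*}i_1^*B'$. Adjunction and induction on $a$ then give
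$$\langle T_{V^\vee}^aB,B'\rangle=\mathrm{EP}(i_1^*B,\ \mathsf t^a\,i_1^*B').$$

The matrices $(c(g,g'))$ in (III) have bounded integer entries. They also have bounded size, since $G$ has finitely many conjugacy classes of maximal tori. So only finitely many matrices occur. Take $\Phi$ to be the product of their characteristic polynomials. ∎

Let $\mathcal A\subset K_0({}^LM)\otimes\mathbb Q$ be the subalgebra generated by the graded pieces of all representations of ${}^LG$. It is stable under the Adams operations $\psi^a$, because $\psi^a(V'_i)=(\psi^aV')_{ai}$. So it is stable under exterior powers. It contains $\lambda^{\pm1}$, $Y$ and $r^\vee$.

**Proposition 4.2.** *For $W\in\mathcal A$ and all $n$, we have $f_n^+(\Phi(V)W)=f_n^-(\Phi(V)W)$.*

*Proof.* Let $J$ be an intertwiner on a family $A$. By compactness, $uJ$ comes from a morphism over $R$ for some nonzero $u\in R$. Its cone is compact over $k$, ULA over $R$, and killed by a nonzero element of $R$. So the cone is finite. This has two consequences.

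1. The class $[\mathrm{Eis}_PA]-[\mathrm{Eis}_{P^-}A]$, in the Grothendieck group of compact sheaves over $k$, is the class of a finite sheaf.
2. We have $\operatorname{ind}(-,J)=\langle-,B_1\rangle-\langle-,B_2\rangle$ with $B_1,B_2$ finite. Take the $(z-1)$-primary summands of the cones of $uJ$ and of $u$.

We may assume that $W$ is a product of graded pieces. Then so is $W^\vee\lambda^n$, and repeated use of $*$, starting from $J_0$, gives an intertwiner on $T_{W^\vee}\sigma_n$. Let $B$ be the finite sheaf that (1) provides for this family. By Proposition 3.1(a),
$$f_n^-(\Phi(V)W)-f_n^+(\Phi(V)W)=\operatorname{ind}(\Phi(T_{V^\vee})B,\ J_n).$$
This vanishes by (2) and Lemma 4.1. ∎

## 5. The very unstable range

A point of $\mathrm{Bun}_P\times_{\mathrm{Bun}_G}\mathrm{Bun}_{P^-}$ is a $G$-bundle with two reductions. Let $E$ and $E'$ be the $M$-bundles induced by the $P$-reduction and the $P^-$-reduction. The determinant of the bundle map $\mathfrak n\to\mathfrak g\to\mathfrak g/\mathfrak p^-$ is a map $\xi(E)\to\xi(E')$. It is invertible exactly where the two reductions are transversal.

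Let $Z$ be the open substack where this map is nonzero on every geometric fibre. Then $Z=\bigsqcup_{\theta\ge0}Z^\theta$, where $\theta=\deg E'-\deg E$, and the zero divisor gives a map $Z^\theta\to\mathrm{Div}^\theta$.

Define an endofunctor $\Omega^\theta$ of $D(\mathrm{Bun}_M)$ as follows: pull back to $Z^\theta$ along $E'$, tensor with $\mathrm{IC}_P\otimes\mathrm{IC}_{P^-}$, and take the $!$-pushforward along $E$. It lowers degrees by $\theta$. Since $Z^0=\mathrm{Bun}_M$, we have $\Omega^0=\mathrm{id}$.

Let $b_n\in\mathrm{Bun}_M$ be the point supporting $\sigma_n$. We use the same name for its image in $\mathrm{Bun}_G$.

**Lemma 5.1.** *Let $\mathcal U\subset\mathrm{Bun}_M$ be a quasicompact open substack containing the trivial bundle, and let $\mathcal U_n$ be its twist by $\lambda_0(\mathcal O(n))$. For $n\gg0$ we have, over $\mathcal U_n$,*
$$\mathrm{CT}_P\mathrm{Eis}_P\,\sigma_n=\sigma_n,\qquad \mathrm{CT}_P\mathrm{Eis}_{P^-}\sigma_n=\sigma_n\oplus\bigoplus_{\theta>0}\Omega^\theta\sigma_n.$$

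*Proof.* Suppose $A_M$ acts on a representation of $M$ by a character $\xi'$. For $E\in\mathcal U_n$, the associated vector bundle has slopes $n\langle\xi',\lambda_0\rangle+O(1)$.

So for large $n$, every $P$-bundle over $\mathcal U_n$ splits, and is a coarsening of the Harder–Narasimhan reduction of its $G$-bundle. Hence $\mathrm{CT}_P\mathrm{Eis}_P\sigma_n$ is supported, within $\mathcal U_n$, at $b_n$. There it equals $\mathfrak q_!\mathfrak q^!\sigma_n=\sigma_n$, because the fibre of $\mathfrak q$ is the classifying stack of an iterated extension of positive Banach–Colmez spaces.

For the second formula it suffices to show that every point with $E,E'\in\mathcal U_n$ lies in $Z$. The $P$-reduction embeds $\xi(E)$ in the vector bundle attached to $\wedge^{\dim N}\mathfrak g$. The $P^-$-reduction filters this bundle, with top quotient $\xi(E')$. All the other graded pieces have slopes at most $n(d-1)+O(1)$, while $\deg\xi(E)=nd+O(1)$. So $\xi(E)\to\xi(E')$ is nonzero for large $n$. ∎

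The next lemma is the only place where the definition of the standard intertwining operator is used.

**Lemma 5.2.** *For $n\gg0$, the map $\mathrm{CT}_P(J_n)$ acts on the summand $\sigma_n$ by an element of $K$ of order zero at $z=1$.*

*Proof.* Let $\mathrm{st}(\mathcal F)\in D(M(F))$ be the stalk of $\mathrm{CT}_P\mathcal F$ at $b_n$. Up to an invertible twist it is $i_{b_n}^*\mathcal F$. For $\tau\in D(M(F))$ put $\tau_n=T_\lambda^n\tau$. The sheaf $\mathrm{Eis}_P\tau_n$ is extended by zero from $b_n$, and $\mathrm{st}(\mathrm{Eis}_P\tau_n)=\tau$.

Write $T=T_V^n$ and $T'=T_{V^\vee}^n$. For $\pi\in D(G(F))$ put $\mathsf R\pi=\mathrm{st}(T\pi)$. The lowest pieces in Proposition 3.1(a) give natural maps
$$\alpha:\mathrm{Eis}_P\tau\to T'\mathrm{Eis}_P\tau_n,\qquad\beta:T'\mathrm{Eis}_{P^-}\tau_n\to\mathrm{Eis}_{P^-}\tau .$$
Let $\alpha^\flat:T\mathrm{Eis}_P\tau\to\mathrm{Eis}_P\tau_n$ and $\beta^\flat:\mathrm{Eis}_{P^-}\tau_n\to T\mathrm{Eis}_{P^-}\tau$ be the adjoint maps.

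The remaining graded pieces are Eisenstein series of sheaves of positive degree. The trivial $G$-bundle has no $P$-reduction of positive degree. So $R\mathrm{Hom}(\pi,\alpha)$ is an isomorphism, and by (II) so is $R\mathrm{Hom}(\beta,\pi)$.

Moreover, $T\pi$ is supported on the open set $\{b\le b_n\}$ [CS, 3.5.3], in which $b_n$ is closed. We obtain
$$\mathrm{Hom}(\pi,i_P^G\tau)=\mathrm{Hom}(T\pi,\mathrm{Eis}_P\tau_n)=\mathrm{Hom}(\mathsf R\pi,\tau),$$
$$\mathrm{Hom}(i_{P^-}^G\tau,\pi)=\mathrm{Hom}(\mathrm{Eis}_{P^-}\tau_n,T\pi)=\mathrm{Hom}(\tau,\mathsf R\pi).$$
The first line identifies $\mathsf R$ with the Jacquet functor $r_P$, and $\epsilon=\mathrm{st}(\alpha^\flat)$ with evaluation at $1$. The second is an adjunction with unit $u=\mathrm{st}(\beta^\flat)\circ u'$, where $u':\tau\to\mathrm{st}(\mathrm{Eis}_{P^-}\tau_n)$ is the unit from (II).

Take $\tau=\sigma_R$. By Proposition 3.1(b), over $K$ the maps $\alpha^\flat$ and $\beta^\flat$ are the projection to and the inclusion of the top summand. So $J_n=\alpha^\flat\circ T(J_0)\circ\beta^\flat$, and
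$$\mathrm{st}(J_n)\circ u'=\epsilon\circ r_P(J_0)\circ u.\tag{5.1}$$

The unit of an adjunction is nonzero on any object that the left adjoint does not kill. So $u$ and $u'$ are nonzero modulo $z-1$. By Lemma 5.1, $u'$ is an endomorphism of $\sigma_R$, so it is a scalar of order zero.

Let $u_0:\sigma_R\to r_Pi_{P^-}^G\sigma_R$ be the inclusion of the open cell in the geometric lemma. It too is nonzero modulo $z-1$. The module $\mathrm{Hom}(\sigma_R,r_Pi_{P^-}^G\sigma_R)$ is torsion-free of rank one over $R$, since the only other possible term of the geometric lemma has a different central character over $K$. So $u$ and $u_0$ differ by a scalar of order zero.

Finally, $\epsilon\circ r_P(J_0)\circ u_0=\mathrm{id}$. This is the defining formula $(J_0f)(1)=\int_Nf$, applied to $f$ supported on $P^-N$. The lemma now follows from (5.1). ∎

## 6. The functors $\Omega^\theta$ and Galois cohomology

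**Lemma 6.1.** *There is a linear form $e:K_0(S)\to\mathbb Z$ with the following property. Let $W$ be a representation of $\hat M$, and let $\gamma$ be an endomorphism of the associated vector bundle on the stack of $L$-parameters of $M$. Then*
$$\sum_i(-1)^i\operatorname{tr}\big(\gamma\mid\mathrm{Ext}^i(\Pi,T_W\sigma)\big)=\sum_{U\in\mathrm{Irr}\,S}e(U)\operatorname{tr}\big(\gamma_{\varphi_\sigma}\mid\mathrm{Hom}_S(U,W)\big).$$
*Moreover $e(1)>0$, and $e$ vanishes in nonzero degrees.*

*Proof.* Let $\mathcal O$ be the coordinate ring of the connected component of $Z^1(W_F,\hat M)$ containing $\varphi_\sigma$. Let $\mathfrak m\subset\mathcal O^{\hat M}$ be the maximal ideal of $\varphi_\sigma$. It kills $\sigma$, hence also $T_W\sigma$. So the finite-dimensional algebra
$$\mathcal B_W=(\mathcal O\otimes\operatorname{End}W)^{\hat M}/\mathfrak m$$
acts on $T_W\sigma$.

The orbit of $\varphi_\sigma$ is closed, so evaluation $\mathcal B_W\to\operatorname{End}_S(W)$ is surjective. An endomorphism vanishing at $\varphi_\sigma$ has characteristic polynomial $x^{\dim W}$ modulo $\mathfrak m$. So the kernel of evaluation is nilpotent, and the simple $\mathcal B_W$-modules are the nonzero spaces $\mathrm{Hom}_S(U,W)$.

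Define $e(U)$ as the multiplicity of $\mathrm{Hom}_S(U,W)$ in $\sum(-1)^i\mathrm{Ext}^i(\Pi,T_W\sigma)$, for any $W$ containing $U$. Comparing with $W\oplus W'$ shows that this does not depend on $W$.

Since $\Pi$ is projective, $e(1)=\dim\mathrm{Hom}(\Pi,\sigma)>0$. If $W$ has nonzero degree, then $\Pi$ and $T_W\sigma$ lie on different components, which gives the vanishing. ∎

**Proposition 6.2.** *Let $W\in\mathrm{Rep}({}^LM)$ have degree $\theta>0$. Then $R\mathrm{Hom}(T_{W^\vee}T_\lambda^n\Pi,\Omega^\theta\sigma_n)$ is perfect and torsion over $R$, and its $\operatorname{len}$ is*
$$\sum_{a\ge1}e\big(W\cdot\psi^a(X^\vee)\big).$$

The sum is finite for degree reasons. The proof has four steps.

### Step 1. Factorization

Stratify $\mathrm{Div}^\theta$ by partitions $\theta=\theta_1+\dots+\theta_s$. Let $\mathcal C_s\subset(\mathrm{Div}^1)^s$ be the complement of the diagonals, and let $\Sigma$ be the group of permutations preserving $(\theta_a)$. The map $(x_a)\mapsto\sum\theta_ax_a$ makes $\mathcal C_s$ a $\Sigma$-torsor over the stratum.

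Away from the $x_a$ the two reductions are transversal, so they identify $E$ with $E'$. By Beauville–Laszlo gluing, a point of $Z^\theta$ over $(x_a)$ consists of:

- a modification $E\dashrightarrow E'$ with $\xi(E')=\xi(E)(\sum\theta_ax_a)$;
- at each $x_a$, a $G$-lattice lying both in the $LN$-orbit of $E$ and in the $LN^-$-orbit of $E'$.

Trivialize $E'$ near a single point of multiplicity $\theta$. The local data form the space
$$\mathcal Z_\theta=(LN^-\cdot1)\cap\mathrm{Gr}_P^\theta\subset\mathrm{Gr}_G,$$
where $\mathrm{Gr}_P^\theta$ is the locus $\operatorname{val}\xi=\theta$. Let $\mathcal K_\theta$ be the $!$-pushforward of $k(\theta/2)[\theta]$ along $\mathcal Z_\theta\to\mathrm{Gr}_M$. It is $L^+M$-equivariant.

By (2.3) and the Künneth formula, $\Omega^\theta$ has a finite filtration indexed by partitions. The piece for $(\theta_a)$ is obtained by applying the Hecke operator with kernel $\boxtimes_a\mathcal K_{\theta_a}$, pushing forward along $\mathcal C_s$ with compact supports, and taking $\Sigma$-invariants.

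### Step 2. The local kernel

We claim that $\mathcal K_\theta$ is a finite extension of shifted Satake sheaves. We also claim that, if $H_\theta$ is the associated graded complex of ${}^LM$-representations, then in the Grothendieck group
$$\sum_{\theta\ge0}[H_\theta]=\big[\operatorname{Sym}\big(r^\vee\oplus r^\vee(1)[1]\big)\big].\tag{6.1}$$

Let $t$ be a local parameter, and let $v$ span the line $\wedge^{\dim N}\mathfrak n\subset\wedge^{\dim N}\mathfrak g$. A point $g\cdot1$ lies in $\mathrm{Gr}_P^\theta$ exactly when $g^{-1}v$ has a pole of order $\theta$. Put $\omega=-m\lambda_0$ with $m$ large. We show that
$$t^\omega\mathcal Z_\theta=(L^+G\cdot t^\omega)\cap\mathrm{Gr}_P^{\theta+\langle\xi,\omega\rangle}.\tag{6.2}$$

The map $u\mapsto u^{-1}v$ is a closed immersion of $N^-$. So the elements $u\in LN^-$ with $u\cdot1\in\mathcal Z_\theta$ have bounded poles, and $t^\omega ut^{-\omega}\in L^+N^-$ for large $m$. This gives one inclusion.

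Conversely, let $gt^\omega$ lie in the right side, with $g\in L^+G$ and $m>\theta$. The pole condition forces every $A_M$-weight component of $g^{-1}v$ of weight other than $\xi$ to vanish modulo $t$. So $g$ lies in $P$ modulo $t$, and $g\in L^+N^-\cdot L^+P$. Since $L^+P$ fixes $t^\omega$, this proves (6.2).

Thus $\mathcal K_\theta$ is, up to shift, twist and central translation, a constant term of the extension by zero of the constant sheaf on a Schubert cell. That sheaf is a finite extension of shifted Tate twists of Satake sheaves. This proves the first claim.

For (6.1) we may assume that $G$ is quasi-split. Indeed, the local construction is pulled back from the adjoint group, and there $(G,P,M)$ is the twist of a quasi-split triple by an $M$-torsor. Choose a Borel subgroup $TU\subset P$ with $T\subset M$.

The weight spaces of $H_\theta$ are computed by the constant term to $T$. For $\nu$ in the coroot lattice with $\langle\xi,\nu\rangle=\theta$, the $\nu$-weight space has the class of
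$$R\Gamma_c\big((LU\cdot t^\nu)\cap(LN^-\cdot1),\,k\big)(\langle\rho_G,\nu\rangle).\tag{6.3}$$
No sign appears, because the total shift $\langle2\rho_G,\nu\rangle$ is even.

For the split form of $G$, (6.2) and [FS, §VI.6] show that the cohomology in (6.3) extends to a local system over $\operatorname{Spd}\mathcal O_F$, equivariantly for pinned automorphisms. So it can be computed in the Witt vector affine Grassmannian.

Let $w\in W_F$ map to the $f$-th power of geometric Frobenius, with $f>0$. Let $G_w$ be the unramified group, over the unramified extension $F_f$ of degree $f$, on which Frobenius acts by the pinned automorphism $w$. If $w\nu=\nu$, the Grothendieck–Lefschetz formula shows that the trace of $w$ on (6.3) is
$$q^{-f\langle\rho_G,\nu\rangle}\operatorname{vol}\{u\in N_w^-(F_f):u\in U_w(F_f)\,\varpi^\nu\,G_w(\mathcal O_{F_f})\}.$$
Multiply by $\nu(y)$, for $y\in\hat T$, and sum over $\nu$. The Gindikin–Karpelevich formula ([L2]; [Ca, Theorem 3.1]) evaluates the sum as
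$$\frac{\det(1-q^{-f}yw\mid\hat{\mathfrak n})}{\det(1-yw\mid\hat{\mathfrak n})}.$$
This is the trace of $yw$ on $\operatorname{Sym}(\hat{\mathfrak n}\oplus\hat{\mathfrak n}(1)[1])$, and such traces determine a virtual representation of ${}^LM$.

The construction is symmetric in $(P,E)$ and $(P^-,E')$. So under either convention for the direction of Hecke operators, the answer involves $\hat{\mathfrak n}$ or its dual. Since $\Omega^\theta$ lowers degrees, it involves $r^\vee$. This proves (6.1).

### Step 3. Passage to Galois cohomology

Filtering each $\mathcal K_{\theta_a}$ replaces the Hecke operator of Step 1 by $T_{\boxtimes H_{\theta_a}}$, compatibly with $\Sigma$. The group $\Sigma$ acts on $\boxtimes H_{\theta_a}$ by the usual Koszul rule. To see this, note that the shift $[\theta]$ is applied to the product as a whole. Before that shift, a representation in even cohomological degree in $H_{\theta_a}$ corresponds to a sheaf with even total cohomology, by the parity noted after (6.3).

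The constant sheaf on $\mathcal C_s$, extended by zero, has a finite $\Sigma$-equivariant resolution by constant sheaves on partial diagonals. Pushforward along a power of $\mathrm{Div}^1$ is the cohomology of the corresponding power of $W_F$. Using (2.2) and $\Pi\otimes\chi_z\cong\Pi\otimes_kR$, the partition $(\theta_a)$ therefore contributes
$$R\Gamma_c\Big(\mathcal C_s,\ R\mathrm{Hom}(\Pi,T_WT_{\boxtimes H_{\theta_a}}\sigma)\otimes\boxtimes_a\eta_z^{-\theta_a}\Big)^\Sigma .$$
This is perfect and torsion over $R$, because every coordinate of every partial diagonal carries a nonzero power of $\eta_z$.

Its $\operatorname{len}$ depends only on the class of the inner $R\mathrm{Hom}$ as a virtual representation of $W_F^s\rtimes\Sigma$. Lemma 6.1 computes that class. So the length in Proposition 6.2 equals $e(W\cdot I_\theta)$, where
$$I_\theta=\sum_{(\theta_a)}\operatorname{len}R\Gamma_c\Big(\mathcal C_s,\ \boxtimes_a\big(H_{\theta_a}\otimes\eta_z^{-\theta_a}\big)\Big)^\Sigma\in K_0(S).$$
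Here $W_F$ acts on $H_{\theta_a}$ through $\varphi_\sigma$, and $\operatorname{len}$ now records the action of $S$.

### Step 4. Computing $I_\theta$

The character of $S\times(W_F^s\rtimes\Sigma)$ on $\boxtimes H_{\theta_a}$ is a product, over the cycles of the permutation, of characters of the $H_{\theta_a}$. So $I_\theta$ depends only on the classes $[H_{\theta_a}]$. By (6.1) we may therefore assume that
$$\bigoplus_\theta H_\theta\otimes\eta_z^{-\theta}=\operatorname{Sym}\Big(\bigoplus_{i>0}L_i\Big),\qquad L_i=\big(r_i^\vee\oplus r_i^\vee(1)[1]\big)\otimes\eta_z^{-i}.$$

For each $(m_i)$ with $\sum im_i=\theta$, push $\boxtimes_iL_i^{\boxtimes m_i}$ forward along
$$\prod_i(\mathrm{Div}^1)^{m_i}\to\mathrm{Div}^\theta,\qquad(x_{i,l})\mapsto\sum i\,x_{i,l}.$$
Take $\prod S_{m_i}$-invariants and sum over all $(m_i)$. By proper base change, the resulting sheaf pulls back on each $\mathcal C_s$ to $\boxtimes_a(H_{\theta_a}\otimes\eta_z^{-\theta_a})$. So $I_\theta$ is $\operatorname{len}$ of its cohomology. By the Künneth formula,
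$$I_\theta=\sum_{(m_i)}\operatorname{len}\bigotimes_i\operatorname{Sym}_R^{m_i}C_i,\qquad C_i=R\Gamma(W_F,L_i).$$

A derived tensor product of two perfect torsion $R$-complexes has $\operatorname{len}=0$. So only the terms with a single nonzero $m_i$ contribute. For the same reason, $C\mapsto\operatorname{len}\operatorname{Sym}^aC$ is additive in exact triangles of torsion complexes, for $a\ge1$. We claim that
$$\operatorname{len}\operatorname{Sym}^aC=\psi^a(\operatorname{len}C).$$
By additivity it suffices to take $C=U\otimes[R\xrightarrow{z-1}R]$, in degrees $-1$ and $0$, with $U$ a representation of $S$. Then $\operatorname{Sym}^aC$ is the exact Koszul complex with terms $\wedge^bU\otimes\operatorname{Sym}^{a-b}U$, with its differential multiplied by $z-1$. Its length is
$$\sum_b(-1)^{b-1}\,b\,[\wedge^bU]\,[\operatorname{Sym}^{a-b}U],$$
which is $\psi^a(U)$ by Newton's identity.

It remains to compute $\operatorname{len}C_i$. Let $H$ be a semisimple representation of $W_F$. Its inertia cohomology is $H^{I_F}$ in degree $0$ and $H^{I_F}(-1)$ in degree $1$. Taking the fibre of $\mathrm{Frob}-1$ gives, for $i\ne0$,
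$$\operatorname{len}R\Gamma(W_F,H\otimes\eta_z^{-i})=[H(-1)^{W_F}]-[H^{W_F}].$$
Applying this to $r_i^\vee$ and $r_i^\vee(1)$ gives $\sum_i\operatorname{len}C_i=X^\vee$. Hence $\sum_{\theta>0}I_\theta=\sum_{a\ge1}\psi^a(X^\vee)$, which proves Proposition 6.2. ∎

## 7. Proof of Theorem A

Fix a homogeneous $W$, and choose $\mathcal U$ in Lemma 5.1 containing the support of $T_{W^\vee}\Pi$. By (II), $f_n^+(W)$ is the index of $\mathrm{CT}_P(J_n)$ on $R\mathrm{Hom}(T_{W^\vee}T_\lambda^n\Pi,-)$. For large $n$ there are three cases.

- If $\deg W<0$, the source and the target vanish.
- If $\deg W=0$, the index is zero by Lemma 5.2.
- If $\deg W>0$, the target vanishes and the source is given by Proposition 6.2.

Hence, for every $W$,
$$f_n^+(W)=-\sum_{a\ge1}e\big(W\cdot\psi^a(X^\vee)\big)\qquad(n\gg0).\tag{7.1}$$

Now exchange $P$ and $P^-$. This replaces $\lambda,V,X$ by $\lambda^{-1},V^\vee,X^\vee$. It replaces $J_0$ by $J_{P^-|P}=j\cdot J_0^{-1}$, where $j=j(\sigma\otimes\chi_z)\in K$. Translation commutes with inverses and with scalars, so the translates of $J_{P^-|P}$ are the maps $j\cdot J_n^{-1}$.

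For $n\ll0$, the analogue of Lemma 5.1 shows that the complexes defining $f_n^-(W)$ have Euler characteristic $e(W)$ over $K$. So the scalar $j$ has index $\operatorname{ord}(j)\,e(W)$, and the analogue of (7.1) reads
$$f_n^-(W)=\operatorname{ord}(j)\,e(W)+\sum_{a\ge1}e\big(W\cdot\psi^a(X)\big)\qquad(n\ll0).\tag{7.2}$$

Write $\wedge_{-1}=\sum_a(-1)^a\wedge^a$, and put
$$W_0=\Phi(V)\,\lambda^{-\deg\Phi}\wedge_{-1}(r^\vee),\qquad D=W_0\cdot\wedge_{-1}(Y).$$
Proposition 4.2 gives $g^+(W_0)=g^-(W_0)$. By Proposition 3.2, we may evaluate the left side at $n\gg0$ and the right side at $n\ll0$. With the conventions $\psi^{-a}(X)=\psi^a(X^\vee)$ and $\psi^0(X)=\dim X$, formulas (7.1) and (7.2) give
$$\big(\operatorname{ord}(j)-\dim X\big)\,e(D)+e\Big(D\cdot\sum_{a\in\mathbb Z}\psi^a(X)\Big)=0.\tag{7.3}$$

The sum over $a$ has finitely many terms in each degree, and it is annihilated by $\wedge_{-1}(r^\vee)$. To see this, evaluate characters at a semisimple element of $S$ and record the degree by a variable $x$. The class $X$ is an integer combination of subrepresentations of $r$. So the sum becomes an integer combination of series $\sum_{a\in\mathbb Z}(yx^i)^a$, where $y$ is an eigenvalue on $r_i$. Each such series is killed by the factor $1-(yx^i)^{-1}$ of $\wedge_{-1}(r^\vee)$. Thus the second term of (7.3) vanishes.

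Since $\Phi$ is monic, $D$ equals $1$ plus terms of negative degree. So $e(D)=e(1)>0$ by Lemma 6.1. Therefore $\operatorname{ord}(j)=\dim X$. This is (2.1), and Theorem A follows. ∎

## 8. Proofs of the corollaries

### Proof of Corollary B

By Solleveld's close fields theorem [So, Theorem D], the parameters of any block in positive characteristic also occur over a $p$-adic field. So assume that $F$ is $p$-adic. The numbers $q_\alpha=q^a$ and $q_{\alpha*}=q^b$ are defined by (1.1), inside the Levi subgroup attached to $\alpha$, in which $M$ is maximal. We have $X_\alpha(\chi_z)=z^{\pm t}$ for some integer $t>0$.

For $m\in\mathbb Z$, define a character of $\mathbb C^\times$ by
$$c_m(\zeta q^s)=\zeta^m\exp(2\pi\sqrt{-1}\,ms)\qquad(|\zeta|=1,\ s\in\mathbb R).$$
For a nonzero rational function $f$, put $\langle f\rangle_m=\sum_{z\in\mathbb C^\times}\operatorname{ord}_z(f)\,c_m(z)$. This is additive in products.

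By Theorem A, $\mu(\sigma\otimes\chi_z)$ is a constant times a product of functions
$$f(z)=\frac{1-yz^i}{1-q^{-1}yz^i},\qquad i\ne0,\ y\in\mathbb C^\times.$$
The zeros of $f$ form a coset of the group of $i$-th roots of unity, and the poles are the zeros multiplied by $q^{1/i}$. If $i\nmid m$, then $c_m$ sums to zero over each of these cosets. If $i\mid m$, then $c_m(q^{1/i})=1$ and the two sums cancel. So $\langle\mu\rangle_m=0$ for every $m$.

Now take $m=lt$ and compute $\langle\mu\rangle_m$ from (1.1). After dividing by $2t$ we get
$$(1-\cos2\pi la)+(-1)^l(1-\cos2\pi lb)=0.$$
For $l=2$ this forces $2a,2b\in\mathbb Z$. For $l=1$ it then gives $a\equiv b\pmod{\mathbb Z}$. So $a+b$ and $a-b$ are integers. ∎

### Proof of Corollary C

Let $\pi$ be any irreducible representation of $\mathrm{Sp}_{2n}(F)$, and let $m=\dim\rho$. Apply Theorem A to the representation $\tau_\rho|\det|^s\otimes\pi$ of $\mathrm{GL}_m\times\mathrm{Sp}_{2n}\subset\mathrm{Sp}_{2m+2n}$. The Fargues–Scholze parameter of $\tau_\rho$ is $\rho$ [FS, I.9.6]. So, up to duality,
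$$r=\big(\rho|\cdot|^s\otimes\mathrm{Std}\circ\varphi_\pi\big)\oplus(\wedge^2\rho)|\cdot|^{2s}.$$

For real $s$, let $o(s)$ be the order of the pole of $\mu$ at $s$, and let $n(s)$ be the multiplicity of $\rho|\cdot|^s$ in the self-dual representation $\mathrm{Std}\circ\varphi_\pi$. Let $\kappa=\dim(\wedge^2\rho)^{W_F}\in\{0,1\}$. In the group ring of $\mathbb R$, Theorem A says that
$$\sum_so(s)x^s=(x-2+x^{-1})\sum_sn(s)x^s+\big(x^{\kappa/2}-2+x^{-\kappa/2}\big).\tag{8.1}$$
This ring is a domain, so the Plancherel measures determine all the multiplicities $n(s)$.

(1) If $\pi$ is supercuspidal, (1.1) shows that the left side of (8.1) is $x^{s_\rho}-2+x^{-s_\rho}$. Reducing exponents modulo $\mathbb Z$ gives $s_\rho\in\kappa/2+\mathbb Z$. For $a\ge1$,
$$(x-2+x^{-1})\big(x^{\frac{a-1}2}+\dots+x^{\frac{1-a}2}\big)=x^{\frac{a+1}2}+x^{-\frac{a+1}2}-x^{\frac{a-1}2}-x^{-\frac{a-1}2}.$$
Summed over the positive $a=2s_\rho-1,\,2s_\rho-3,\dots$, the right side telescopes to $x^{s_\rho}+x^{-s_\rho}-x^{\kappa/2}-x^{-\kappa/2}$. So the stated multiplicities are the solution of (8.1).

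(2) For tempered $\pi$, Arthur's parameter satisfies Langlands' formula [Ar, Proposition 2.3.1]. Its semisimplification therefore satisfies (8.1) as well. So the two semisimple parameters agree after composition with $\mathrm{Std}$. They are then conjugate under $\mathrm O_{2n+1}=\mathrm{SO}_{2n+1}\times\{\pm1\}$, hence under $\mathrm{SO}_{2n+1}$. The general case follows from the Langlands classification and compatibility with parabolic induction. ∎

Part (1) is the analogue for Fargues–Scholze parameters of Mœglin's description of cuspidal parameters [Mœ]. The use of Plancherel measures to characterize parameters follows [GT] and [DHKM].
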